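# Convex polytopes that admit face-to-face tilings

Claude

*Autonomous unpublished manuscript*

**Abstract.** The convex polygons that tile the plane fall into finitely many types, each described by equations on sides and angles. We determine how far this persists in higher dimensions. Fix $d$, $k$ and $n$, and consider sets of $k$ convex $d$-polytopes with at most $n$ facets each. We prove that the sets admitting a face-to-face tiling fall into finitely many types, each described by congruences between facets and linear equations on dihedral angles. No symmetry of the tiling is assumed. It follows that the face-to-face tiling problem is decidable for fixed $d,k,n$, and that a periodic face-to-face tiling, if one exists, can be found with boundedly many translation classes of tiles. The main step is a uniform bound on the number of tiles meeting at a point, which also holds without the face-to-face hypothesis. The classification itself needs that hypothesis: for suitable fixed $k$ and $n$, the unrestricted tiling problem in dimension three is undecidable.

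*Keywords:* tiling, convex polytope, Schläfli formula, decidability

## 1. Preliminaries

A *protoset* is a tuple $\mathscr P=(P_1,\dots,P_k)$ of convex $d$-polytopes in $\mathbb E^d$, where $d\ge 2$. We write $\mathcal C(d,k,n)$ for the class of protosets whose members have at most $n$ facets each. The protoset *admits* a tiling $\mathscr T$ if the tiles of $\mathscr T$ are congruent copies of the $P_i$ that cover $\mathbb E^d$ and have disjoint interiors. Reflections are allowed, and a prototile may go unused. We record with each tile an index $i$ and an isometry carrying $P_i$ onto it. Each face of a tile is thus a copy of a definite face of a prototile.

A tiling is *face-to-face* if any two tiles are disjoint or meet in a common face. It is *periodic* if it is invariant under a lattice of $d$ independent translations, in which case we choose the recorded isometries compatibly with that lattice. The *valence* of a point is the number of tiles containing it.

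A *ridge* is a face of dimension $d-2$. Let $E$ be the set of all ridges of all prototiles. For $e\in E$, let $\theta_e\in(0,\pi)$ be the dihedral angle at $e$, and let $|e|$ be the $(d-2)$-volume of $e$, taken to be $1$ when $d=2$. For $m\in\mathbb R^E$, put $m\cdot\theta=\sum_e m_e\theta_e$.

The *scheme* of a protoset is the list of its face lattices, with the vertices numbered. Only finitely many schemes occur in $\mathcal C(d,k,n)$. The protosets with a given scheme, parametrized by their vertex coordinates, form a semialgebraic set, the *realization space* of the scheme.

A *system* consists of a scheme and finitely many conditions of the following two kinds.

1. A specified combinatorial isomorphism between two facets preserves the distances between vertices.
2. A specified vector $m$ of nonnegative integers satisfies $m\cdot\theta=2\pi$.

The protosets satisfying a system form a *type*.

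We use two standard tools. The first is Schläfli's formula. Let $G$ be a nonempty face of a polytope $P$, possibly $P$ itself, and take a small ball centered at a relative interior point of $G$. Let $\omega(G)$ be the fraction of this ball filled by $P$. For a ridge $e\supseteq G$, let $\omega(G,e)$ be the fraction filled by $e$ of the $(d-2)$-dimensional section of the ball by the affine hull of $e$. Put $\omega(G,e)=0$ for all other ridges.

**Schläfli's Formula** [Mil]. *If $P$ moves smoothly in its realization space, then*
$$\sum_{e\subset P}|e|\,\theta_e'=0 \tag{1}$$
*and*
$$\omega(G)'=\frac1{2\pi}\sum_{e\subset P}\omega(G,e)\,\theta_e'. \tag{2}$$

Equation (2) is immediate when $G$ has codimension at most $2$. Otherwise the link of $G$ is a spherical polytope of dimension $q\ge2$. Then (2) is the usual formula $V'=(q-1)^{-1}\sum \operatorname{vol}(e)\,\theta_e'$ for that link, divided by $\operatorname{vol}S^q=2\pi\operatorname{vol}S^{q-2}/(q-1)$.

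The second tool is o-minimality. The word *definable* will refer to the structure $\mathbb R_{\mathrm{an,exp}}$, which is o-minimal and has analytic cell decomposition [DM]. Semialgebraic sets and the function $\arccos$ are definable. So is the volume of the members of a semialgebraic family of bounded sets [CLR]. Hence $\theta_e$, $|e|$, $\omega(G)$ and $\omega(G,e)$ are definable functions on each realization space.

**Lemma 1 (The Curve Lemma).** *Let $y_1,\dots,y_s$ be definable functions on a definable set $Z$. Suppose they all tend to $+\infty$ along some sequence in $Z$. Then $Z$ contains a smooth curve along which every $y_j$ has positive derivative.*

*Proof.* By definable choice [vdD], there is a definable map $t\mapsto\gamma(t)\in Z$ with $y_j(\gamma(t))>t$ for all $j$. For large $t$, the curve $\gamma$ and the functions $y_j\circ\gamma$ are smooth, and each derivative $(y_j\circ\gamma)'$ has constant sign. This sign is positive because $y_j\circ\gamma\to+\infty$. ∎

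### 1.1 Tilings by Convex Polytopes

Mann, McLoud-Mann and Von Derau [MMV] showed that, for each $i$, finitely many types of convex pentagon admit $i$-block transitive tilings. Their search for $i\le3$ produced the fifteenth type. Such a search says nothing about larger $i$ or about aperiodic tiles. Rao [Rao] disposed of both by a computer-assisted proof that the fifteen types are complete.

In higher dimensions, the general finiteness theorems assume symmetry. Delone [Del] proved finiteness of combinatorial types for tile-transitive face-to-face tilings. Dolbilin, Dress and Huson [DDH] extended this to any fixed number of transitivity classes. Without such an assumption, the literature deals with special cases, notably tetrahedra [Edm, BDKS, CS].

We replace the bound on transitivity classes by a bound on the number and complexity of the shapes. The first result is a crystallographic restriction that applies whether or not the tiles around a point are related by symmetries.

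**Theorem 1.** *For all $d,k,n$ there is a constant $C$ such that the following hold for every $\mathscr P\in\mathcal C(d,k,n)$.*

1. *In every periodic tiling admitted by $\mathscr P$, all points have valence at most $C$.*
2. *If $\mathscr P$ admits a tiling, then it admits one in which all points have valence at most $C$. This tiling can be taken face-to-face if $\mathscr P$ admits a face-to-face tiling.*

The point is that $C$ does not depend on how thin the tiles are. No such bound holds for all tilings, as the radial tilings of the plane by thin isosceles triangles show. The statement is also special to Euclidean space: it fails for lunes on the sphere and for the $(2,3,N)$ triangles in the hyperbolic plane.

Our main result is the following.

**Theorem 2.** *For all $d,k,n$ there is a finite list of systems such that a protoset in $\mathcal C(d,k,n)$ admits a face-to-face tiling if and only if it satisfies a system on the list. A sublist characterizes the protosets that admit periodic face-to-face tilings. Moreover, there is a number $i_0(d,k,n)$ such that each of the latter admits a periodic face-to-face tiling with at most $i_0$ translation classes of tiles.*

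Taking $k=1$, the convex polytopes with a given number of facets that tile face-to-face fall into finitely many types, in every dimension. This includes any that do so only aperiodically. A search for periodic face-to-face tilings through blocks of increasing size, in the manner of [MMV], finds no new tiles beyond a finite stage.

The last result shows that the face-to-face hypothesis cannot be removed from Theorem 2.

**Theorem 3.** *Let $K$ be any set of positive integers whose complement is recursively enumerable. There are $k$, $n$ and protosets $\mathscr P_M\in\mathcal C(3,k,n)$, for $M=1,2,\dots$, such that $\mathscr P_M$ admits a tiling of $\mathbb E^3$ if and only if $M\in K$. Their coordinates are real algebraic numbers computable from $M$. The only prototiles that depend on $M$ are heptahedra, whose length grows with $M$.*

Undecidability is known for boundedly many nonconvex tiles with unboundedly many sides [DL, Sta], and for unboundedly many convex polygons [Dž]. Džuklevski [Dž], following Yang and Zhang [YZ], asks about a fixed number of convex tiles in the plane. Theorem 3 settles the three-dimensional version of that question, even with the number of faces fixed.

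Several of our ingredients have earlier sources.

- The counting in Section 2 goes back to Debrunner [Deb] and Lagarias and Moews [LM]. It appears as a linear feasibility condition in [Rao] and [CS], and Rao likewise discards configurations of density zero.
- Letting an integer order vary continuously is familiar from deformations of hyperbolic cone manifolds.
- The gluing argument in Section 4 is the classical one of Poincaré and Alexandrov; see [Thu].
- Section 5 enforces matching rules through generic angles, as [Dž] does in the plane. Long tiles are also used to measure distances in [Oll].

## 2. Combinatorial Results Concerning Ridges

Let $p$ be a relative interior point of a ridge of a tile, and let $L$ be the affine hull of that ridge. Call $p$ *regular* if, in each tile containing $p$, the smallest face containing $p$ has an affine hull that contains $L$. The other points of the ridge lie in finitely many affine subspaces of dimension less than $d-2$. So almost every point of every ridge is regular.

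Near a regular point, the tiling is the product of $L$ with a fan of plane sectors. Each sector is a dihedral angle of a tile, except that one may be a half-plane, coming from a facet. Let $m_e$ be the number of copies of $e\in E$ that contain $p$. Then
$$m\cdot\theta\in\{\pi,2\pi\}.$$
We call any vector $m\in\mathbb Z_{\ge0}^E$ with this property a *species*. A given protoset has finitely many species. The species of a regular point is locally constant along $L$, so a species that occurs in a tiling occurs on a set of positive $(d-2)$-volume.

Consider the following equations in nonnegative unknowns $\lambda_m$, one for each species, and $f_1,\dots,f_k$:
$$\sum_m\lambda_m\,m_e=f_i\,|e|\qquad\text{for every } i \text{ and every ridge } e \text{ of } P_i. \tag{3}$$
A species $m$ is *feasible* if (3) has a solution with $\lambda_m>0$.

**Lemma 2.** *Only feasible species occur in a periodic tiling. If $\mathscr P$ admits a tiling, then it admits one in which only feasible species occur. The same holds for face-to-face tilings.*

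*Proof.* For a periodic tiling, pass to the quotient torus. Let $f_i$ be the number of tiles of index $i$, and let $\lambda_m$ be the $(d-2)$-volume of the set of regular points of species $m$. Both sides of (3) equal the total volume of the copies of $e$.

In general, let $\Omega$ be the space of all tilings admitted by $\mathscr P$, with the topology of convergence of the recorded isometries on bounded regions. Boundedly many tiles meet any given ball, so $\Omega$ is compact and metrizable.

The face-to-face tilings form a closed subset of $\Omega$. Indeed, in such a tiling, two tiles at bounded distance are joined by a chain of bounded length in which consecutive tiles share a facet. There are finitely many ways to match two facets. So the relative position of the two tiles belongs to a finite set depending only on $\mathscr P$ and the distance bound. In a limit of face-to-face tilings, any two tiles therefore have a relative position that occurs in a face-to-face tiling.

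The translation group is amenable. Hence $\Omega$, or its face-to-face part, carries an invariant Borel probability measure whenever it is nonempty. Let $f_i$ be the expected number of tiles of index $i$ whose centroids lie in a unit cube. Let $\lambda_m$ be the expected $(d-2)$-volume of the set of regular points of species $m$ in that cube. Both random quantities are bounded Borel functions of the tiling.

Compute the expected volume of the copies of $e$ inside a cube of side $R$, first by species and then by tiles. This gives
$$R^d\sum_m\lambda_m m_e=R^df_i|e|+O(R^{d-1}),$$
and (3) follows. If $\lambda_m=0$, then by invariance $m$ almost surely occurs nowhere. So almost every tiling has only feasible species. ∎

## 3. Possible Species and Valences

The next lemma is the heart of the paper. If feasible species could be arbitrarily large, we could increase the number of tiles around a ridge continuously. The angles there would have to shrink, and Schläfli's formula leaves nothing to compensate for this.

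**Lemma 3.** *There is a constant $C_0(d,k,n)$ such that every feasible species $m$ of every protoset in $\mathcal C(d,k,n)$ satisfies $\sum_e m_e\le C_0$.*

*Proof.* Suppose there is a sequence of protosets with feasible species $m^0$ for which $\sum_e m^0_e\to\infty$. We may assume they all have the same scheme. Put $s=\#E$.

For each protoset, take a solution of (3) in which $m^0$ has positive weight. Apply Carathéodory's theorem for cones to the remaining terms. We obtain species $m^1,\dots,m^s$, with repetitions allowed, and numbers $\lambda_0>0$, $\lambda_1,\dots,\lambda_s\ge0$ and $f_i\ge0$, such that
$$\sum_{j=0}^s\lambda_j\,m^j_e=f_i|e|\quad(e\subset P_i),\qquad m^j\cdot\theta=c_j\pi\quad(0\le j\le s), \tag{4}$$
where $c_j\in\{1,2\}$. Pass to a subsequence on which each $c_j$ is constant and each entry $m^j_e$ either is constant or tends to infinity. At least one entry of $m^0$ tends to infinity.

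Now allow the unbounded entries to be real variables, keeping the other entries and the $c_j$ fixed. Let $Z$ be the set of all tuples, consisting of a protoset with our scheme and values of $\lambda$, $f$ and the variable entries, that satisfy (4) and the stated sign conditions. The set $Z$ is definable. By Lemma 1, it contains a smooth curve along which every variable entry has positive derivative.

Along this curve, each $(m^j)'$ is a nonnegative vector, and $(m^0)'\ne0$. Differentiating the second group of equations in (4) gives $m^j\cdot\theta'=-(m^j)'\cdot\theta$. Combining this with (1) and the first group gives
$$0=\sum_i f_i\sum_{e\subset P_i}|e|\,\theta_e'
=\sum_j\lambda_j\,m^j\cdot\theta'
=-\sum_j\lambda_j\,(m^j)'\cdot\theta<0.$$
This is a contradiction. ∎

The spherical form of Schläfli's formula extends the bound from ridges to all points.

*Proof of Theorem 1.* By Lemmas 2 and 3, it suffices to bound the valence of a point $p$ in a tiling whose species all satisfy $\sum_e m_e\le C_0$. Let $\mathcal M$ be the set of species occurring in the tiling.

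For each face $G$ of a prototile, let $N_G$ be the number of copies of $G$ that contain $p$ in their relative interior. The valence of $p$ is $\sum_G N_G$. Measuring volume in a small ball about $p$ gives
$$\sum_G N_G\,\omega(G)=1. \tag{5}$$
Measuring the copies of each ridge $e$ in the same ball, by tiles and by species, gives numbers $\nu_m\ge0$ such that
$$\sum_G N_G\,\omega(G,e)=\sum_{m\in\mathcal M}\nu_m\,m_e\qquad(e\in E). \tag{6}$$

Suppose the valences are unbounded along a sequence of examples. There are finitely many possibilities for the scheme, for $\mathcal M$, and for the values $m\cdot\theta$ with $m\in\mathcal M$. We may assume that all of these are constant. We may also assume that each $N_G$ either is constant or tends to infinity.

Treat the unbounded $N_G$ and the $\nu_m$ as real variables. Equations (5) and (6), together with the prescribed values of $m\cdot\theta$, describe a definable set. Lemma 1 gives a curve in this set along which every $N_G'$ is nonnegative and at least one is positive. Also $m\cdot\theta'=0$ along the curve for every $m\in\mathcal M$. Differentiating (5), and using (2) and (6), we get
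$$0=\sum_G N_G'\,\omega(G)+\frac1{2\pi}\sum_{m\in\mathcal M}\nu_m\,m\cdot\theta'
=\sum_G N_G'\,\omega(G)>0.$$
This contradiction proves the theorem. ∎

## 4. Types of Protosets Admitting Face-to-Face Tilings

Every face-to-face tiling $\mathscr T$ determines a system $\Sigma(\mathscr T)$. Two tiles sharing a facet determine a combinatorial isomorphism between facets of prototiles, and we include the condition that it preserve distances. Each ridge of $\mathscr T$ has a species $m$, and we include the condition $m\cdot\theta=2\pi$. The protoset of $\mathscr T$ satisfies $\Sigma(\mathscr T)$.

**Lemma 4 (The Gluing Lemma).** *If a protoset $\mathscr Q$ satisfies $\Sigma(\mathscr T)$, then $\mathscr Q$ admits a face-to-face tiling combinatorially isomorphic to $\mathscr T$. If $\mathscr T$ has a lattice of translations with $i$ orbits of tiles, then so does the new tiling.*

*Proof.* Replace each tile of $\mathscr T$ by the corresponding member of $\mathscr Q$, and glue these polytopes in the pattern of $\mathscr T$. The conditions of the first kind make the gluing maps isometries. We obtain a piecewise Euclidean complex $Y$ combinatorially isomorphic to $\mathscr T$. Barycentric subdivision shows that $Y$ is homeomorphic to $\mathbb E^d$. Since its cells have finitely many shapes, its length metric is complete [BH, Theorem I.7.19].

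We claim that $Y$ is locally isometric to $\mathbb E^d$ at each relative interior point of a face. We use induction on the codimension $c$ of the face. The cases $c=0$ and $c=1$ are clear, and the conditions of the second kind give the case $c=2$.

For $c\ge3$, a neighborhood of the point lies in the product of $\mathbb E^{d-c}$ with the Euclidean cone over the link of the face. This link is homeomorphic to $S^{c-1}$, because the corresponding link in $\mathscr T$ is. By induction, the cone is flat away from its apex, so the link is locally isometric to the unit sphere. Being compact and simply connected, the link is isometric to the unit sphere. This proves the claim.

Thus $Y$ is a complete, simply connected, flat manifold, and so it is isometric to $\mathbb E^d$. Its cells form the required tiling.

A lattice of translations of $\mathscr T$ preserves the gluing pattern. It therefore acts on $Y$ by isometries, freely, properly and cocompactly, with the same number of orbits of tiles. By Bieberbach's theorem, an abelian crystallographic group consists of translations. ∎

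*Proof of Theorem 2.* Consider all face-to-face tilings $\mathscr T$, by protosets in $\mathcal C(d,k,n)$, whose species satisfy $\sum_e m_e\le C_0$. Let the list consist of their systems $\Sigma(\mathscr T)$. It is finite, because there are finitely many schemes, facet isomorphisms and vectors of this size.

A protoset that admits a face-to-face tiling satisfies a listed system, by Lemmas 2 and 3. Conversely, a protoset that satisfies a listed system admits a face-to-face tiling, by Lemma 4.

By Lemmas 2 and 3, the system of every periodic face-to-face tiling is on the list. These systems form the sublist. For each of them, choose one periodic tiling that gives rise to it. Let $i_0$ be the largest number of orbits of tiles under the lattices of these finitely many tilings. Lemma 4 now gives the remaining assertions. ∎

**Corollary 1.** *Fix $d,k,n$. In each realization space, the protosets that admit a face-to-face tiling form a semialgebraic set. So do those that admit a periodic face-to-face tiling. For protosets in $\mathcal C(d,k,n)$ with real algebraic coordinates, both properties are decidable.*

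*Proof.* Conditions of the first kind are polynomial equations. The functions $\cos\theta_e$ and $\sin\theta_e$ are semialgebraic, so the condition $m\cdot\theta\in2\pi\mathbb Z$ is semialgebraic. The function $m\cdot\theta$ is constant on each connected component of the resulting set. Hence $m\cdot\theta=2\pi$ selects a union of components, which is again semialgebraic. All these sets are defined over the real algebraic numbers, so membership is decidable. The algorithm tests the systems on the finite list. ∎

The corollary provides an algorithm for each fixed $d,k,n$. No single algorithm works for all $k$, by the edge-to-edge construction in [Dž].

## 5. Tilings That Are Not Face-to-Face

We now prove Theorem 3. The plan is to simulate a fixed set of Wang tiles by generic Voronoi cells. These cells leave narrow vertical channels that must contain rods, and the length of a rod supplies the input $M$.

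We use the following theorem.

**Simulation Theorem** [AS, DRS]. *Let $S\subset\{0,1\}^{\mathbb Z}$ be the set of sequences avoiding a recursively enumerable family of words. There are a finite set $\mathcal W$ of Wang tiles and a map $b:\mathcal W\to\{0,1\}$ with the following property. As $w$ ranges over the Wang tilings of $\mathbb Z^2$, the arrays $b(w(x,z))$ are exactly the arrays $(x,z)\mapsto s_z$ with $s\in S$.*

Apply it with the forbidden words $11$ and $10^M1$ for $M\notin K$. We call $b$ the *flag*.

### 5.1 The Prototiles

Let $w$ be a Wang tiling. Give each grid point $(x,y,z)\in\mathbb Z^3$ a *label*, consisting of $w(x,z)$ and the residues of $x,y,z$ modulo $3$. Call the point *axial* if $x\equiv y\equiv0\pmod 3$. Fix a small rational number $\delta>0$, and place *sites* as follows.

- At an axial point with flag $0$, place a *cluster* of six sites. It consists of a *core* site at the point itself and five *ring* sites. The ring sites are the vertices of a horizontal regular pentagon of circumradius $\delta$ centered at the core, with the same orientation in all clusters.
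- At every other grid point, place one *free* site, displaced from the point by a vector $\xi_a$ that depends only on the label $a$. We require $|\xi_a|<\delta$. A free site at an axial point is a *plug*.

For now, take all coordinates of the vectors $\xi_a$ to be algebraically independent. The Voronoi tiling of the sites is the *model* determined by $w$.

Choose $\delta$ so small that the cells belonging to each grid point lie within distance $1/100$ of the unit cube centered there. The neighbors of a cell then belong to the surrounding $3\times3\times3$ block of grid points, in which all labels are different. Modulo translations in $3\mathbb Z^3$, only finitely many cells occur in models. We record three further properties.

**(M1)** The core cells along an axis lie in a vertical prism over a regular pentagon of inradius $\delta/2$. Every point of this prism has a core or a plug among its nearest sites. Hence a run of $M$ core cells between two plugs forms a convex heptahedron, which we call a *rod of length $M$*. Each end of the rod is a pentagonal facet shared with a plug cell and determined by the label of that plug.

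**(M2)** An edge that belongs to a free cell belongs to exactly three cells, by genericity. Their sites form a triangle $T$. The dihedral angle of the cell of $v\in T$ at this edge is $\pi$ minus the angle of $T$ at $v$. We give this edge of that cell the *name* $(T,v)$. Here $T$ is taken modulo $3\mathbb Z^3$, together with the labels of its free vertices.

Every other edge involves only sites from one cluster or from two consecutive clusters, and the Voronoi diagram of those sites is a product. Thus the unnamed edges of ring cells and rods are:

- horizontal edges of ring cells, with angle $90^\circ$;
- vertical edges of ring cells, with angle $126^\circ$;
- long edges of rods, with angle $108^\circ$.

Every ring cell has an edge of the second kind.

**(M3)** Two free cells whose grid points are at distance $1$ share a facet, which we call a *grid facet*. Some edge of this facet belongs to three free cells. Indeed, the two unit cubes share a square, and for at least one side of that square all four surrounding cubes carry free sites. Near the midpoint of that side, no other cells are present.

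Let $\mathscr P_M$ consist of all free cells and ring cells that occur in models, modulo $3\mathbb Z^3$, together with the rods of length $M$ for all choices of labels of the two end plugs. The numbers of prototiles and facets do not depend on $M$. Neither do the dihedral angles.

### 5.2 Possible Species

**Lemma 5.** *The species of $\mathscr P_M$ have the following properties.*

1. *A species containing an edge of a free cell, or an end edge of a rod, consists of exactly three edges. They are named $(T,v)$, for the three vertices $v$ of a single triangle $T$.*
2. *A species containing an unnamed edge of angle $126^\circ$ contains a long edge of a rod.*

*Proof.* Let $m$ be a species, and let $m_{T,v}$ be the number of its edges named $(T,v)$. As in Corollary 1, the equation of $m$ is a semialgebraic condition on the displacements $\xi$, defined over the real algebraic numbers. It holds at a point with algebraically independent coordinates, so it holds on a neighborhood of that point.

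Fix a free label. Translate all triangles having a vertex with this label so that this vertex is the same site $p$. Move $p$, keeping all other displacements fixed. By analytic continuation, the angle sum of $m$ stays constant on the complement of the lines spanned by the sides opposite $p$. This complement is connected.

Let $\ell$ be one of these lines, oriented and given a unit-speed coordinate. For a site $q\in\ell$ with coordinate $h_q$, let $\alpha_q$ be the angle between $\ell$ and $p-q$. If $h_q<h_r$, the triangle $pqr$ has angles
$$\alpha_r-\alpha_q,\qquad \alpha_q,\qquad \pi-\alpha_r \tag{7}$$
at $p$, $q$ and $r$ respectively. The triangles with a side on $\ell$ therefore contribute an expression $\text{const}+\sum_q c_q\alpha_q$ to the angle sum. The contributions of all other triangles are analytic near a general point of $\ell$.

Suppose $p$ is at distance $\rho$ from $\ell$, and its projection to $\ell$ has coordinate $h$. Then, locally,
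$$\alpha_q=\text{const}+\frac{\rho}{h-h_q}+O(\rho^2).$$
Since $\rho$ is not differentiable along $\ell$, we must have $\sum_q c_q/(h-h_q)=0$ for an interval of values of $h$. Hence every $c_q$ is zero.

If $\ell$ carries a side of only one triangle $T$, then (7) shows that the three numbers $m_{T,v}$ are equal. The contribution of $T$ is then a whole number of *triples*, each with angle sum $2\pi$.

By genericity, and because no three sites of one cluster are collinear, only one other case can arise. The line $\ell$ is vertical, passes through three consecutive cluster sites $q_-,q,q_+$, and carries sides of $T=pq_-q$ and $T'=pqq_+$. In this case the equations for the coefficients give
$$m_{T,q_-}=m_{T,p},\qquad m_{T',q_+}=m_{T',p},\qquad
m_{T,q}-m_{T,p}=m_{T',q}-m_{T',p}=:\kappa .$$
The two dihedral angles at $q$ are supplementary. So $T$ and $T'$ together contribute
$$2\pi(m_{T,p}+m_{T',p})+\kappa\pi.$$
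If $\kappa<0$, this is at least $3\pi$, which is impossible. Their contribution therefore consists of triples and of $\kappa\geq 0$ *pairs* of supplementary edges. An edge in such a pair is neither an edge of a free cell nor an end edge of a rod.

Thus every species is a sum of triples, pairs and unnamed edges. A triple already has angle sum $2\pi$, which proves the first assertion.

For the second, the species contains no triple, so its unnamed angles sum to $180^\circ$ or $360^\circ$. The only such combination of $90^\circ$, $108^\circ$ and $126^\circ$ that uses $126^\circ$ is $126^\circ+126^\circ+108^\circ$. ∎

From now on we use only the geometric and combinatorial properties listed in Section 5.1 and the finite list of species. These amount to finitely many semialgebraic conditions on $\xi$, defined over the real algebraic numbers and independent of $M$. They persist near our generic choice. We may therefore replace $\xi$ by a nearby rational choice. The coordinates of $\mathscr P_M$ are then real algebraic and computable from $M$.

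### 5.3 Adjacency Conditions

Fix any tiling admitted by $\mathscr P_M$. A free tile is *in model position* if its recorded isometry is a translation in $3\mathbb Z^3$.

**Lemma 6.** *Let $A$ be a free tile in model position, with site $p$. Let $F$ be a grid facet of $A$, facing the site $p'$ of its model. Then $F$ is also a grid facet of a free tile in model position whose site is $p'$, with the same label as in the model of $A$.*

*Proof.* By Lemma 5, no edge of a free tile belongs to a species with angle sum $\pi$. Such an edge therefore cannot run through the relative interior of a facet of another tile.

Choose an edge of $F$ as in (M3). At a regular point of this edge, all three tiles are free. Let $B$ be the one having a facet $F'$ that overlaps $F$. If $F'\ne F$, then an edge of one of these polygons runs through the interior of the other, which we have excluded. Hence $F'=F$.

Each edge of $F$ is named $(T,p)$, where $T=pp'q$ and the site $q$ depends on the edge. By Lemma 5, the coinciding edge of $B$ is named $(T,p')$ or $(T,q)$. The tile $B$ has a single free label. The site $p'$ and those sites $q$ that are free all have different labels. So the edge of $B$ is named $(T,p')$ in every case.

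It follows that $B$ has the label of $p'$, and that $F'$ is its facet facing $p$. In model coordinates, $F$ and $F'$ are the same polygon, since their edges come from the same triangles. The tiling matches these polygons edge by edge and places $A$ and $B$ on opposite sides of them. This determines the isometry of $B$, and puts $B$ in model position. ∎

Join two free tiles when they share a grid facet, and call each connected component a *network*.

**Lemma 7.** *If a free tile occurs, then all free tiles belong to one network. After moving the whole tiling by an isometry, they are all in model position. Along each axis, the sequence that marks grid points occupied by plugs with $1$, and the other grid points with $0$, belongs to $S$.*

*Proof.* Put one free tile in model position. By Lemma 6, its whole network is in model position. The nonaxial grid points form a connected subgraph of the grid, and each carries a free site in every model. So the network occupies all of them. No grid point is occupied twice, because the two tiles would overlap.

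The network therefore has density at least $\frac89(0.98)^3>\frac12$. The same would be true of any other network, so there is only one.

Labels at adjacent occupied grid points occur together in some model. Hence the labels in each plane $y\equiv1\pmod3$ form a Wang tiling. By Lemma 6, an axial point $(x,y,z)$ is occupied by a plug exactly when the label at $(x,y+1,z)$ has flag $1$. The Simulation Theorem gives the last assertion. ∎

### 5.4 Proof of Theorem 3

Suppose $M\in K$. The periodic sequence with period $10^M$ belongs to $S$. Take a model with this sequence of flags, and merge each run of core cells into a rod. The result is a tiling admitted by $\mathscr P_M$.

Conversely, suppose $\mathscr P_M$ admits a tiling. We first show that it contains both a rod and a free tile. By Lemma 5, a ring tile forces a rod, and a rod forces a plug tile. If a free tile occurs, then Lemma 7 and the exclusion of $11$ give a free tile whose model has a cluster at an adjacent grid point. That tile has an edge whose triangle contains a ring site, so a ring tile occurs. Thus all three kinds of tile are present. Put the network in model position.

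Let $R$ be a rod in the tiling, and let $F$ be one of its ends. The five edges of $F$ come from triangles $T_1,\dots,T_5$, each consisting of a plug $p$, a core and a ring site. By Lemma 5, an edge named $(T_j,p)$ of some plug tile runs along the $j$th edge of $F$.

By Lemma 7, distinct plug tiles are at distance at least $0.98$, whereas $F$ has diameter $O(\delta)$. So these five edges belong to a single plug tile. In that tile, they bound the facet facing the core. The two pentagons have the same five edge lines in the same cyclic order, so they coincide edge by edge. The rod lies on the opposite side from the plug. Hence $R$ is attached to the plug exactly as in a model, and it runs vertically along the axis.

The same argument applies at the other end of $R$. The two plugs therefore lie on one axis, at levels differing by $M+1$. There is no plug between them, since $R$ passes through the intervening grid points. By Lemma 7, the word $10^M1$ occurs in a sequence of $S$. Hence $M\in K$. ∎

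Taking $K$ to be nonrecursive gives the following contrast with Corollary 1.

**Corollary 2.** *There are $k$ and $n$ for which no algorithm decides whether $k$ convex polyhedra, each with at most $n$ faces and with real algebraic coordinates, admit a tiling of $\mathbb E^3$.*

## 6. Future Work

Three questions are left unresolved here.

First, our lists depend on the number of facets. We have not bounded the number of facets of a single convex polyhedron that tiles $\mathbb E^3$, which is a long-standing problem [GS]. By Theorem 2, such a bound is now the only thing missing from a proof that all convex face-to-face space-fillers fall into finitely many types.

Second, Theorem 3 uses many prototiles. We do not know whether single convex polyhedra with at most $n$ faces have a finite classification in $\mathbb E^3$ when tilings need not be face-to-face.

Third, our proof gives no value for $C_0$. An explicit value would reduce the classification in Theorem 2 to an explicit finite collection of combinatorial tiling problems. For small $n$, these might be within reach of searches like those of [MMV] and [Rao].
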